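\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{con}{Conjecture (Iwaniec--Sarnak)}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thms}{Theorem}[section]
\newtheorem{lemma}[thms]{Lemma}
\newtheorem{proposition}[thms]{Proposition}

\newcommand{\R}{\operatorname{Re}}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\cR}{\mathcal R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{$L^p$-norms of Maass forms for $p\le 24/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, with no unproved hypothesis, the Iwaniec--Sarnak conjecture $\|\phi\|_p\ll_\epsilon t_\phi^\epsilon$ for Hecke--Maass cusp forms in the range $p\le24/5$. The bound holds on the whole modular surface, where Ki had obtained it for $p\le4$, and on compact arithmetic surfaces attached to maximal orders. At $p=24/5$ it contains the sup-norm bound $t_\phi^{5/12+\epsilon}$ of Iwaniec and Sarnak on compact sets. The proof combines the two-ends Furstenberg inequality with an amplified large values estimate.
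\end{abstract}
\maketitle

\section{Introduction}

A high frequency eigenfunction on a negatively curved surface is expected to resemble a random wave, and so to have no large peaks. For Hecke--Maass forms, the quantum unique ergodicity theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound} rules out concentration on the scale of the surface. Concentration on smaller scales is measured by $L^p$-norms, which are the subject of this paper.

Put $\Gamma=PSL_2(\Z)$ and $\mathbb X=\Gamma\backslash\mathbb H$. By a Hecke--Maass form we mean a real cusp form $\phi$ on $\mathbb X$, even or odd, such that
\begin{enumerate}[label=(\roman*)]
\item $\Delta\phi+(\frac14+t_\phi^2)\phi=0$ with $t_\phi>0$,
\item $T_n\phi=\lambda_\phi(n)\phi$ for all $n\ge1$, where $T_nf(z)=n^{-1/2}\sum_{ad=n}\sum_{b\bmod d}f(\frac{az+b}d)$,
\item $\int_{\mathbb X}\phi^2\frac{dxdy}{y^2}=1$.
\end{enumerate}
The expected size of its norms is as follows \cite{IwS}, \cite{Sa}.

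\begin{con}
If $\mathbb K\subset\mathbb X$ is compact, $2<p\le\infty$ and $\epsilon>0$, then $\|\phi\|_{L^p(\mathbb K)}\ll_{\mathbb K,\epsilon}t_\phi^\epsilon$.
\end{con}

Sogge's general estimate \cite{So} has the exponent $1/8$ for $p=4$ and $1/6$ for $p=6$. Iwaniec and Sarnak \cite{IwS} proved $\|\phi\|_\infty\ll t_\phi^{5/12+\epsilon}$, and Humphries and Khan \cite{HuK} proved $\|\phi\|_4\ll t_\phi^{3/152+\epsilon}$. Ki \cite{Ki} then settled the conjecture for $p\le4$. The asymptotic formula for the fourth moment, found by Buttcane and Khan \cite{BuK} under the Lindel\"of hypothesis, has recently been made unconditional by Zhu \cite{Zh}. None of these works reaches an exponent $p>4$ of the conjecture. Our main result does.

\begin{thm}\label{t:main}
For every Hecke--Maass form $\phi$ on $\mathbb X$ and every $\epsilon>0$,
\[
\int_{\mathbb X}|\phi(z)|^{24/5}\,\frac{dxdy}{y^2}\ll_\epsilon t_\phi^\epsilon .
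\]
\end{thm}

\begin{rem}
1. By Theorem \ref{t:main} and Bernstein's inequality, a fixed compact set contains $O(t_\phi^{2+\epsilon}V^{-24/5})$ points that are $t_\phi^{-1}$-separated and satisfy $|\phi|\ge V$. The case of one point is the Iwaniec--Sarnak bound. The conjecture for any larger $p$ would therefore lower their exponent $5/12$. We do not prove it for any $p>24/5$.

2. The proof has two parts. The first follows the wave packets of $\phi$ through all scales. It shows that a large $L^p$-norm can only come from almost orthogonal bushes of geodesics, each focusing once. Its tools are the two-ends Furstenberg inequality of Wang and Wu \cite{WW}, which rests on \cite{OS} and \cite{RW}, the two-ends reduction of Wolff \cite{Wo}, and the bush argument of Bourgain \cite{Bo}. Wang and Wu pair their inequality with decoupling, whereas we differentiate with respect to the scale. Restriction theory is applied to general eigenfunctions in \cite{GWX}, and a propagation argument for the restriction problem appears in \cite{OA}. We use no result from these two papers.

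3. The second part bounds the number of bushes by the Hal\'asz--Montgomery method \cite{Mo}, with the amplifier of \cite{IwS}. Amplification on a single geodesic tube is due to Marshall \cite{Ma}; see also Hou and Huang \cite{HH}. The Fourier expansion, on which Ki's proof is built, serves here only to control the cusp and the parabolic matrices.
\end{rem}

Interpolation with the sup-norm bound gives the next estimates. The second improves the exponent $\frac5{12}-\frac5{3p}$ of \cite{Ki}.

\begin{cor}
For every Hecke--Maass form $\phi$ on $\mathbb X$,
\[
\|\phi\|_p\ll_\epsilon t_\phi^\epsilon\quad(2\le p\le\tfrac{24}5),\qquad
\|\phi\|_p\ll_\epsilon t_\phi^{\frac5{12}-\frac2p+\epsilon}\quad(\tfrac{24}5\le p\le\infty).
\]
\end{cor}

The argument also applies when there is no cusp. In that setting \cite{HuK} gives the exponent $3/152$ for $p=4$, and \cite{HH} gives $5/36$ for $p=6$.

\begin{thm}\label{t:cpt}
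Let $\mathcal O$ be a maximal order in an indefinite quaternion division algebra over $\mathbb Q$, and let $\mathcal O^1$ be its group of norm one units. Every $L^2$-normalized Hecke--Maass form $\phi$ on $\mathcal O^1\backslash\mathbb H$ with $t_\phi\ge1$ satisfies $\|\phi\|_{24/5}\ll_{\mathcal O,\epsilon}t_\phi^\epsilon$.
\end{thm}

\section{Preliminaries}

We write $t=t_\phi$. For $\mathcal N\subset\Z$, let $\phi_{\mathcal N}$ be the sum of the terms with $n\in\mathcal N$ in
\[
\phi(z)=\sum_{n\ne0}\rho_\phi(n)\sqrt y\,\mathrm K_{it}(2\pi|n|y)e(nx).
\]
By \cite{HoL}, $|\rho_\phi(n)|\ll t^\epsilon e^{\pi t/2}|\lambda_\phi(|n|)|$. The function $e^{\pi t/2}\mathrm K_{it}(v)$ is $O(e^{-v/5})$ for $v\ge2t$, and for all $v>0$ we have \cite[pp.~1527--1528]{GRS}
\begin{equation}\label{e:bessel}
e^{\pi t/2}\mathrm K_{it}(v)\ll\min\bigl(t^{-1/3},|t^2-v^2|^{-1/4}\bigr).
\end{equation}

\begin{lemma}\label{l:four}
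(1) For $X\ge1$, $\sum_{n\le X}\lambda_\phi(n)^8\ll X(Xt)^\epsilon$.

(2) For $t^{-10}\le V\le t$,
\[
\int_V^{2V}\!\!\int_0^1|\phi_{\mathcal N}|^2\frac{dxdy}{y^2}\ll t^\epsilon V^{-1}\min(1,V\#\mathcal N/t)^{3/4}.
\]

(3) For $y\ge t^{2/3}$, $\phi(z)\ll t^{1/6+\epsilon}$.
\end{lemma}

\begin{proof}
Part (1) is known (compare \cite{LY}), and we recall the reason. Let $\alpha_p$ be a Satake parameter with $|\alpha_p|\ge1$. By \cite{Kim} and \cite{Li}, $\log L(1+\epsilon,\mathrm{sym}^4\phi\times\mathrm{sym}^4\phi)=o(\log t)$. Comparing logarithms gives $\prod_p(1-|\alpha_p|^8p^{-1-\epsilon})^{-1}\ll t^\epsilon$, and $|\lambda_\phi(p^j)|\le(j+1)|\alpha_p|^j$.

By \eqref{e:bessel}, $\int_V^{2V}e^{\pi t}\mathrm K_{it}(2\pi|n|y)^2\frac{dy}y\ll t^{-1}(1+|n|V/t)^{-10}$. So (2) follows from Parseval's identity, H\"older's inequality and (1). For (3), use Cauchy's inequality, (1), and $\sum_{n\ge1}e^{\pi t}\mathrm K_{it}(2\pi ny)^2\ll t^{-2/3}+y^{-1}$.
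\end{proof}

Our geometric input is the following.

\begin{thms}[Wang--Wu]\label{t:ww}
Fix $0<\epsilon_2<\epsilon_1<1$ and $\epsilon>0$. Let $\mathcal L$ be a family of lines $x=a+by$ with $a,b=O(1)$, repetitions allowed. Suppose that each disc of radius $\rho\ge\delta$ in the $(a,b)$-plane contains at most $\nu\rho/\delta$ of them. For $\ell\in\mathcal L$, let $Z(\ell)$ be a set of at least $\alpha/\delta$ squares of the $\delta$-grid, lying in a fixed bounded set and within $O(\delta)$ of $\ell$. Suppose that each disc of radius $\delta^{\epsilon_1}$ contains $O(\delta^{\epsilon_2}\#Z(\ell))$ of these squares. Then
\[
\#\bigcup_\ell Z(\ell)\gg\delta^{\epsilon+O(\epsilon_1)}\,\nu^{-1}\alpha^{3/2}\delta^{-1}\#\mathcal L .
\]
\end{thms}

For lines with $\delta$-separated directions this is the two-ends Furstenberg inequality of \cite[\S2]{WW}. The general case reduces to it. Average over $y_0$ in a unit interval away from the squares. For some $y_0$, only $O(\nu\log(2/\delta)\#\mathcal L)$ pairs of lines are within $\delta$ of each other at height $y_0$. Hence $\gg\#\mathcal L/(\nu\log(2/\delta))$ lines are $\delta$-separated at that height. Now send the line $y=y_0$ to infinity by a projective map.

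We next count matrices. Identify $G=PSL_2(\mathbb R)$ with the unit tangent bundle of $\mathbb H$. Let $C_0$ be a large constant, which may be increased finitely often. For $Y\ge1$, let $\Omega_Y$ be the set of $g\in G$ with $gi$ within distance $C_0$ of $iY$.

A real matrix $b$ acts on $\mathbb R^2=\mathbb C$ by $v\mapsto b^+v+b^-\bar v$, and $\det b=|b^+|^2-|b^-|^2$. For $0<\theta,d\le1$ define the convex body
\[
\cR=\cR(\theta,d)=\{b:\ |b^+|\le C_0,\ |\I b^+|\le C_0\theta,\ |b^-|\le C_0d,\ |\I b^-|\le C_0\theta d\}.
\]
Its elements of determinant one are stable under inverses and, after increasing $C_0$, under products. For such an element $b$, expanding the square gives
\begin{equation}\label{e:mom}
\I\bigl((bv)^2-v^2\bigr)\ll\theta\bigl(|\R v^2|+(\theta+d)|v|^2\bigr).
\end{equation}
Let $g\in\Omega_Y$. The nonzero vectors of $g^{-1}\Z^2$ have length $\gg Y^{-1/2}$, and a sector of radius $X$ and angle $\varphi$ contains $O(1+\varphi X^2)$ primitive ones. So sums over primitive vectors satisfy
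\begin{equation}\label{e:prim}
\sum_{|v|\le X}|v|^{-2}\ll Y+\log(2+X),\qquad\sum_{|v|\le X}|v|^{-1}\ll Y^{1/2}+X .
\end{equation}

If $\gamma$ is a primitive integer matrix with $\det\gamma>0$, we say that $h=\gamma/\sqrt{\det\gamma}$ has height $\hgt h=\sqrt{\det\gamma}$. Let $N_1(g,g';M)$ be the number of $h$ with $\hgt h\le M$ and $g^{-1}hg'\in\cR$. Let $N_2(g,g';M)$ count those among them whose height is an integer.

\begin{lemma}\label{l:count}
Let $g,g'\in\Omega_Y$ and $M\ge1$.

(1) $N_1(g,g';M)\ll M(1+M\theta)(1+YMd+M^2\theta d^2)$.

(2) For $q=1,2$, $N_q(g,g;M)\ll M^{3-q+\epsilon}(1+YMd+M^2\theta^2d^2)$.

(3) If $M^2\theta d$ and $YMd$ are below a small constant, then only $O(M^\epsilon)$ of the $h$ counted by $N_2(g,g;M)$ have any given height.
\end{lemma}

\begin{proof}
(1) We bound the number of all points of the lattice $g^{-1}M_2(\Z)g'$ in $M\cR$, and we may assume $M\theta\ge1$. Up to bounded distortion this lattice is $\Z^2\times Y^{-1}\Z\times Y\Z$, and its generator of length $\asymp1/Y$ is a singular matrix.

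Suppose $Md\le1$. Cover $M\cR$ by $O(M^2\theta)$ balls of small fixed radius. Lattice points in one ball differ by multiples of that generator, and singular elements of $2M\cR$ have norm $O(Md)$. So each ball contributes $O(1+YMd)$.

Suppose $Md>1$. The body has volume $O(M^4\theta^2d^2)$, its sections by proper subspaces have volume $O(M^3\theta d)$, and all sublattices have covolume $\gg1/Y$. Apply the volume bound in the subspace spanned by the lattice points of the body.

(2) For $q=1$ use (1). For $q=2$ we use a divisor argument, as in \cite{Te}. Write $h=\gamma/\ell$ with $\ell=\hgt h$, and put $\gamma_0=2\gamma-\tr\gamma$. Then $g^{-1}\gamma_0g\in2M\cR$. Adding scalars to $\gamma_0$ and using the count in (1), we find $O(M(1+YMd+M^2\theta^2d^2))$ possible $\gamma_0$. If $\det\gamma_0=4\ell^2-(\tr\gamma)^2$ is nonzero, then $\gamma_0$ determines $h$ up to $O(M^\epsilon)$ choices. Otherwise $g^{-1}\gamma_0g$ has norm $O(Md)$. It is an integer multiple of a nilpotent matrix of norm $\asymp|v|^2$, attached to a primitive $v\in g^{-1}\Z^2$. By \eqref{e:prim} there are $O(1+YM^{1+\epsilon}d)$ such $\gamma_0$, and each allows at most $M$ values of $\ell$.

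(3) A nonzero $\gamma_0$ has positive determinant, since otherwise $g^{-1}\gamma_0g$ would have norm $O(Md)$ and be too short for the lattice. The commutator of two matrices $\gamma_0$, conjugated by $g$, has norm $O(M^2\theta d)$. Its determinant is an integer and hence zero. But the commutator is traceless and orthogonal to $\gamma_0$, and $\det$ is negative definite on such matrices. So it vanishes. Thus all the $\gamma$ are integers of one imaginary quadratic field, and $O(\ell^\epsilon)$ of them have norm $\ell^2$.
\end{proof}

For $g\ne g'$ we can bound $N_2$ well only on average, because the quadric $\det h=1$ contains rational lines.

\begin{lemma}\label{l:avg}
Let $g_1,\dots,g_K\in\Omega_Y$, $M\theta\ge1$ and $W\ge Y$. Assume the following for all $X\ll M^{1/2}$, all $\max(\theta,d)\le\eta\le1$ and all intervals $\mathcal I$ of length $\theta\eta X^2$: there are at most $WK\eta X^2$ pairs $(i,v)$ with $v$ primitive in $g_i^{-1}\Z^2$ and
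\[
X\le|v|\le2X,\qquad|\R v^2|\le\eta|v|^2,\qquad\I v^2\in\mathcal I .
\]
Then
\[
\sum_{i,i'}N_2(g_i,g_{i'};M)\ll K^2M\theta+(MY)^\epsilon K^2M^2\theta d\,(M\theta+W).
\]
\end{lemma}

\begin{proof}
We begin with the simplex principle for quadrics (compare \cite{KS}). Cover $\cR\cap SL_2(\mathbb R)$, with bounded overlap, by $O(M\theta+M^3\theta^2d)$ balls whose radius is a small multiple of $1/M$. Suppose that $h_1,h_2,\dots$, of integer heights $\ell_1,\ell_2,\ldots\le M$, give points of one ball. Then $\det(h_1-h_2)=2-\tr(h_1^{-1}h_2)$ lies in $(\ell_1\ell_2)^{-1}\Z$, so it vanishes. The differences therefore span a totally isotropic subspace of the nondegenerate ternary space $h_1^\perp$. Hence the points are collinear.

Their line is $\{h\in SL_2:h(j'v_0')=jv_0\}$, with $v_0,v_0'\in\Z^2$ primitive and $j,j'$ coprime positive integers. In suitable bases of $\Z^2$ its elements are triangular with diagonal $(j/j',j'/j)$. Their heights are divisible by $jj'$, so their remaining entries are $jj'/M^2$-separated. Put $v=jg_i^{-1}v_0$ and $v'=j'g_{i'}^{-1}v_0'$. Then $|v|\asymp|v'|$, and the points $g_i^{-1}hg_{i'}$ are $\gg|v|^2/M^2$ apart. If the ball contains two of them, then $|v|^2\ll M$. Let $\Lambda(v,v')$ be the length of the segment $\{b\in\cR:\det b=1,\ bv'=v\}$. We have shown that
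\begin{equation}\label{e:lines}
N_2(g_i,g_{i'};M)\ll M\theta+M^3\theta^2d+M^2\sum_{0<|v|^2\ll M}\ \sum_{v'}\frac{\Lambda(v,v')}{|v|^2},
\end{equation}
where $v\in g_i^{-1}\Z^2$ and $v'\in g_{i'}^{-1}\Z^2$.

The segment has direction $(b^+,b^-)=(iv\overline{v'},-ivv')$. This gives $\Lambda\ll d$ and $\Lambda|\R(vv')|\ll\theta d|v|^2$. It also gives $\Lambda\ll\theta$, because $|\R(v\overline{v'})|\gg|v|^2$ when $\theta$ is small. Since $v'=\pm v+O((\theta+d)|v|)$, we obtain
\[
\Lambda(v,v')\ll\theta d/\eta,\qquad\eta\asymp\theta+d+|\R v^2|/|v|^2 .
\]
Fix dyadic sizes $X$ of $|v|$ and $\eta$, the latter enlarged by a constant factor and capped at $1$. Then $v$ and $v'$ lie in $\mathcal V=\{v:|v|\asymp X,\ |\R v^2|\le\eta|v|^2\}$. Partition $\mathbb R$ into intervals $\mathcal I$ of length $\theta\eta X^2$. Let $n(\mathcal I)$ count the pairs $(i,v)$ with $v\in\mathcal V\cap g_i^{-1}\Z^2$ and $\I v^2\in\mathcal I$. By \eqref{e:mom} and \eqref{e:lines}, it suffices to show
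\begin{equation}\label{e:nI}
\sum_{\mathcal I}n(\mathcal I)^2\ll(MY)^\epsilon K^2\eta X^2(M\theta+W).
\end{equation}
The set $\mathcal V$ lies in two centred rectangles of size $O(X)\times O(\eta X)$, which we treat one at a time. Call $i$ regular if the points of $g_i^{-1}\Z^2$ in the rectangle span the plane. We may treat regular and irregular indices separately.

For regular indices, Cauchy's inequality reduces \eqref{e:nI} to the case $K=1$. There are $O(\eta X^2)$ pairs with $v=\pm v'$. For the other pairs write $v\mp v'=jp$ and $v\pm v'=j'p'$, with $p,p'$ primitive, $|p|\le|p'|$ and $j,j'\ge1$. Then
\[
jj'|p|^2\ll\eta X^2,\qquad jj'|\I(pp')|\le\theta\eta X^2 .
\]
Given $p,j,j'$ and the dyadic size of $p'$, the sector bound leaves $O(1+\theta\eta X^3/(jj'|p|))$ choices for $p'$. By \eqref{e:prim}, the total is
\[
\ll(MY)^\epsilon\bigl(\eta X^2Y+\theta\eta X^3(Y^{1/2}+X)\bigr)\ll(MY)^\epsilon\eta X^2(Y+M\theta).
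\]

For an irregular index, every $v$ is a multiple of one primitive vector. Restrict its length to a dyadic size $X_0$. Then $\sum_{\mathcal I}n(\mathcal I)\ll KX/X_0$. The hypothesis, applied to each multiple, gives $n(\mathcal I)\ll(X/X_0)WK\eta X_0^2$. The product of these two bounds proves \eqref{e:nI}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Fix a large integer $J$, let $t$ be large in terms of $J$, and put $H=\lfloor t^{1/(2J)}\rfloor$. Implied constants may depend on $J$. We write $U\la V$ if $U\ll H^CV$ with $C$ \emph{independent of $J$}. A quantity is negligible if it is $O(t^{-A})$ for every $A$.

By Lemma \ref{l:four}, the region $y\ge t^{2/3}$ contributes $O(t^{7/15-2/3+\epsilon})$. Let $1\le Y\le t^{2/3}$, and let $\mathcal D$ be the disc of radius $3$ about $iY$. It contains $\gg Y$ translates of the part of the fundamental domain with $Y/2\le y\le2Y$. So it suffices to prove, for each $\epsilon>0$ and all large $J$, that
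\begin{equation}\label{e:goal}
\int_{\mathcal D}|\phi|^{24/5}\frac{dxdy}{y^2}\la t^\epsilon Y .
\end{equation}

\medskip\noindent\emph{Wave packets.}
We use the semiclassical calculus with parameter $1/t$; see \cite{Zw}. By a microlocal partition of unity, $\phi$ equals on $\mathcal D$, up to a negligible error, a sum of $O(1)$ functions $F\circ g^{-1}$ with $F=\mathcal A(\phi\circ g)$. Here $g\in\Omega_Y$, and $\mathcal A$ comes from a fixed finite list of pseudodifferential operators. Its kernel is supported near $(i,i)$, and its microsupport lies in a small neighbourhood of the covector $dy$ at $i$.

For $\frac12\le y\le\frac32$ and small $\xi$ put
\[
S(y,\xi)=\int_1^y\sqrt{v^{-2}-\xi^2}\,dv,\qquad Ef(z)=t^{1/2}\int e^{it(x\xi+S(y,\xi))}f(\xi)\,d\xi .
\]
With a smooth cutoff $\chi_0$ to small $\xi$, set
\[
f_\tau(\xi)=\frac{t^{1/2}\chi_0(\xi)}{4\pi^2}\iint F(z)e^{-i\tau y-it(x\xi+S(y,\xi))}dxdy .
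\]
Then $F=\int e^{i\tau y}Ef_\tau\,d\tau$ up to a negligible error. Let $P=-i\partial_y-t(\partial_yS)(y,-i\partial_x/t)$. On the microsupport of $\mathcal A$, the symbol of $P/t$ is a smooth multiple of the principal symbol of $t^{-2}\Delta+1$. So $PF$ has the same form as $F$, and by iteration $\|P^AF\|_2\ll_At$. Thus $|\tau|>H$ contributes negligibly. We fix $|\tau|\le H$ and $f=f_\tau$, and it remains to bound $\iint|Ef|^{24/5}dxdy$ over the strip $\frac12\le y\le\frac32$.

For each \emph{level} $0\le k<J$ put
\[
r_k=H^{-2k},\qquad\theta_k=t^{-1/2}H^k,\qquad w_k=r_k\theta_k=1/(t\theta_k).
\]
Divide $[\frac12,\frac32)$ into intervals $I$ of length $r_k$, with midpoints $y_I$. Let $\bT_k$ be the set of \emph{packets} $T=(I_T,x_T,\xi_T)$, where $I_T$ is such an interval, $x_T\in w_k\Z$ and $\xi_T\in\theta_k\Z$. Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_n\chi(\xi-n)^2=1$, and put
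\[
\psi_T(\xi)=(2\pi\theta_k)^{-1/2}\chi\Bigl(\frac{\xi-\xi_T}{\theta_k}\Bigr)e^{-it(x_T\xi+S(y_I,\xi))},\qquad I=I_T .
\]
For each $I$ these functions form a Parseval frame. The \emph{axis} of $T$ is the geodesic
\[
x_T(y)=x_T+\partial_\xi S(y_I,\xi_T)-\partial_\xi S(y,\xi_T).
\]
It passes through $z_T=x_T+iy_I$, and $x_T'(y)-x_{T'}'(y)\asymp\xi_T-\xi_{T'}$. Let $y\in I_T$, and let $T'\in\bT_{k+1}$ have $I'=I_{T'}\subset I_T$. Since $tr_k\theta_k^2=1$, integration by parts gives
\begin{equation}\label{e:gram}
\begin{split}
E\psi_T(z)&\ll w_k^{-1/2}(1+|x-x_T(y)|/w_k)^{-A},\\
\langle\psi_T,\psi_{T'}\rangle&\ll(\theta_k/\theta_{k+1})^{1/2}(1+|x_{T'}-x_T(y_{I'})|/w_k)^{-A}.
\end{split}
\end{equation}

For $T\in\bT_0$ we have $\langle f,\psi_T\rangle=\langle\phi,\Psi_T\rangle_{L^2(\mathbb H)}$, where
\[
\Psi_T\circ g=\frac{y^2}{4\pi^2}\mathcal A^*\bigl(e^{i\tau y}E(\chi_0\psi_T)\bigr).
\]
We call $\Psi_T$ a \emph{beam}. Clearly $\|\sum c_T\Psi_T\|_2\ll\|c\|_2$. Moreover, $\Psi_T\circ g$ is $e^{it(x\xi_T+S(y,\xi_T))}$ times a compactly supported amplitude, whose derivatives of order $n$ are
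\begin{equation}\label{e:beam}
\ll t^{1/4+n/2}(1+t^{1/2}|x-x_T(y)|)^{-A}.
\end{equation}
Indeed, these bounds hold for $e^{i\tau y}E(\chi_0\psi_T)$. They are preserved by $\mathcal A^*$, whose kernel is $t^2$ times a function smooth in $z$ and Schwartz in $t(z-z')$. Along the axis, the hyperbolic gradient of the phase is the unit tangent vector. We may discard the packets with $|x_T|>1$, so that only bounded $x_T$ and small $\xi_T$ occur from now on.

\medskip\noindent\emph{Heavy and light segments.}
A \emph{scale} is a number $t^{-1/2}H^n$ with $n\in\Z$ and $|n|\le2J$. A \emph{bush} of level $k$ and size $(w,\theta)$, at height $y=\I z$, is a set
\[
B(z,\xi;w,\theta)=\{T\in\bT_k:\ y\in I_T,\ |x_T(y)-x|\le w,\ |\xi_T-\xi|\le\theta\}.
\]
If $w=r_k\theta$ we call it a \emph{box} of angle $\theta$. For a finite set $\bS\subset\bT_k$, let $\nu(\bS)$ be the maximum of $\#(\bS\cap B)\theta_k/\theta$ over boxes $B$ whose angle is a scale in $[\theta_k,1]$. A \emph{segment} of $T$ is the part of its axis over an interval of level $k+1$ inside $I_T$.

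\begin{lemma}\label{l:inc}
Let $\bS\subset\bT_k$ and $\nu=\nu(\bS)$. We can declare $O(H^{2/J})$ segments of each $T\in\bS$ \emph{heavy}, and the others \emph{light}, so that the following holds. Let $N(B)$ be the number of $T\in\bS\cap B$ that are light at the height of $B$. Let $w,\theta$ be scales with $w_k\le w\le r_k\theta$, and consider bushes of size $(w,\theta)$.

(1) $N(B)^2\la n_1n_2$, where $n_1=\min(\nu,w/w_k)\,w/w_k$ and $n_2=\nu\theta/\theta_k$.

(2) For $N\ge1$, let $e_T$ be the measure of the set of heights at which $T$ is light and lies in a bush with $N(B)\ge N$. Then
\[
\sum_{T\in\bS}e_T\la\Bigl(\frac{\nu w}{w_kN}\Bigr)^2r_k\#\bS .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:inc}]
Both claims survive when more segments are made heavy. So we may treat each claim, each size and each dyadic $N$ separately. Put $\delta=w/(r_k\theta)$. We may assume $\theta\le1$. We may also assume $\delta\le H^{-4}$, since otherwise $N(B)\la n_1\le n_2$ and both claims are trivial.

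(1) Select disjoint subsets of $\bS$ for as long as possible, each lying in a bush and having at least $(n_1n_2)^{1/2}$ elements. For each selected packet, make heavy the segment at the height of its bush and the two adjacent segments.

A bush $B$ contains fewer than $(n_1n_2)^{1/2}$ unselected packets. The selected sets that meet $B$ lie in one box of angle $O(\theta)$, so there are $\la(n_2/n_1)^{1/2}$ of them. In such a set, the packets counted by $N(B)$ pass within $w$ of two points whose heights differ by at least $r_kH^{-2}$. They lie in a box of angle $O(H^2w/r_k)$, so there are $\la n_1$ of them. This proves (1).

(2) Cover $\bT_k$, with bounded overlap, by boxes of angle $O(\theta)$ such that every bush lies in one of them. We may then assume that $\bS$ lies in one box. The map $(x,y)\mapsto(x,x^2+y^2)$ takes geodesics to lines. Follow it by an affine map that brings the region swept out by the box, of size $r_k\theta\times r_k$, to unit size. Horizontal distance $w$ from an axis becomes distance $\asymp\delta$, and segments get length $\asymp H^{-2}$. The lines satisfy the hypothesis of Theorem \ref{t:ww} with a constant $\la\nu'=\nu w/w_k$.

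Say that a $\delta$-square is on a segment if it lies within a large constant times $\delta$ of it. Call the square rich if it is on light segments of at least $N$ packets. Let $Z(T)$ be the set of rich squares on light segments of $T$, and put $\Sigma=\sum_T\#Z(T)$. It suffices to arrange that $\Sigma\la(\nu'/N)^2\delta^{-1}\#\bS$.

Start with all segments light. For each $T$, consider the $O(H^{1/J})$ light segments that carry more than $H^{-1/J}\#Z(T)$ squares of $Z(T)$. Let $Z'(T)$ consist of the squares of $Z(T)$ on the other light segments. If $\sum\#Z'(T)\le H^{-1/(4J)}\Sigma$, make the former segments heavy and repeat. This can happen only $O(J^2)$ times before $\Sigma=0$.

Otherwise the packets with $\#Z'(T)\ge H^{-1/(2J)}\#Z(T)$ account for at least half of $\sum\#Z'(T)$. Their sets $Z'(T)$ satisfy the condition of Theorem \ref{t:ww} with $\delta^{\epsilon_1}=H^{-2}$ and $\delta^{\epsilon_2}=H^{-1/(2J)}$. Only finitely many pairs $(\epsilon_1,\epsilon_2)$ occur. Pass to a subfamily $\bS'$ with $\#Z'(T)\asymp\alpha/\delta$ and $\alpha\delta^{-1}\#\bS'\ga\Sigma$. There are at most $\Sigma/N$ rich squares, so the theorem with $\epsilon=1/J$ gives $\Sigma/N\ga\alpha^{1/2}\Sigma/\nu'$. Hence $\alpha\la(\nu'/N)^2$, which is the required bound.
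\end{proof}

\medskip\noindent\emph{Chains.}
For $T\in\bT_k$ and $T'\in\bT_{k+1}$, write $T\to T'$ if
\[
I'=I_{T'}\subset I_T,\qquad|\xi_T-\xi_{T'}|\le2\theta_{k+1},\qquad|x_{T'}-x_T(y_{I'})|\le H^{1/J}w_k .
\]
We \emph{propagate} a vector $c$ on $\bT_k$ to the vector $c'_{T'}=\sum_{T\to T'}c_T\langle\psi_T,\psi_{T'}\rangle$. By \eqref{e:gram} and the frame property, this map has norm at most $2$ for each fixed $I'$. Up to a negligible error, it takes the coefficients of $f$ at level $k$ to those at level $k+1$.

Call $T\in\bT_k$ an \emph{ancestor} of $T'\in\bT_l$ if a path of arrows leads from $T$ to $T'$. In that case
\begin{equation}\label{e:anc}
\xi_T-\xi_{T'}\ll\theta_l,\qquad x_T(y)-x_{T'}(y)\ll H^{1/J}w_k\quad(y\in I_{T'}).
\end{equation}
By \eqref{e:anc} there are $O(H^{1/J})$ choices for each intermediate packet, and hence $\la1$ such paths.

A bush of level $k$ is \emph{admissible} if $w,\theta$ are scales, $\theta_k\le\theta\le1$, and either $w=w_k$, or $k=0$ and $w_0\le w\le\theta$. Its \emph{score} for a vector $c$ is
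\[
\|c1_B\|_2^2\,\theta^{-5/7}w^{-2/7}.
\]
We now decompose the coefficients of $f$, starting at level $0$. Given a vector of level $l$, discard the entries below $t^{-100}$. Split the remaining support into $(\log t)^{O(1)}$ sets $\bS_l$, so that each restriction $c^{(l)}$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $|c^{(l)}_T|^2\asymp\mu_l$ on $\bS_l$, for some $\mu_l$.
\item For $k<l$ and scales $w,\theta$, let $N_k(T';w,\theta)$ be the number $N(B(z_{T'},\xi_{T'};w,\theta))$ formed from $\bS_k$. It is constant up to a factor $2$ for $T'\in\bS_l$.
\item For some $u_l$, every admissible bush has score at most $2u_l$. Moreover, $\bS_l$ is a disjoint union of sets $Q$, contained in admissible bushes of one common size $(w,\theta)$, with $\|c^{(l)}1_Q\|_2^2\ge u_l\theta^{5/7}w^{2/7}$.
\end{enumerate}
Dyadic splitting gives (a) and (b). For (c), repeatedly remove a bush of largest score, and group the removed sets by size and dyadic score.

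Next apply Lemma \ref{l:inc} to $\bS_l$. The propagation of $c^{(l)}$ is the sum of two vectors, one using only the heavy segments $(T,I')$ and one using only the light segments. Continue with each of the two, and call the level $l$ heavy or light accordingly. In this way we obtain $(\log t)^{O(1)}$ \emph{chains} $c^{(0)},\dots,c^{(J-1)}$. Up to an error of $L^{24/5}$-norm $O(1)$, $Ef$ is the sum over all chains of $\sum_Tc_T^{(J-1)}1_{I_T}(y)E\psi_T$.

Fix a nonzero chain and put
\[
m_k=\|c^{(k)}\|_2^2,\qquad\sigma_k=r_km_k,\qquad a_k=\mu_k/w_k,\qquad D_k=\nu(\bS_k)a_k .
\]
Thus $a_k$ is the density of mass in one packet, and $D_k\ge a_k$ is the largest density in a box. A box that attains $\nu(\bS_k)$ has $\|c^{(k)}1_B\|_2^2\asymp D_kr_k\theta$. Only $O(H)$ directions occur at level $J-1$. So by \eqref{e:gram} the chain contributes
\begin{equation}\label{e:leaf}
\la\sigma_{J-1}D_{J-1}^{7/5}
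\end{equation}
to the integral in \eqref{e:goal}.

For $k\le l$ we have $c^{(l)}=\Pi_{kl}c^{(k)}$, where $\Pi_{kl}:\ell^2(\bS_k)\to\ell^2(\bS_l)$ is a product of propagations and coordinate projections. Let $\mathbb U\subset\bS_l$ lie over one interval, and let $\mathbb U^-$ be the set of its ancestors in $\bS_k$. Then
\begin{equation}\label{e:prop}
\|c^{(l)}1_{\mathbb U}\|_2\ll\|c^{(k)}1_{\mathbb U^-}\|_2,\qquad|\Pi_{kl}(T',T)|\la(\theta_k/\theta_l)^{1/2}.
\end{equation}
The entry vanishes unless $T$ is an ancestor of $T'$. If $k$ is light, only ancestors that are light over $I_{T'}$ need be counted. In particular, if some $T'\in\bS_l$ has $N$ such ancestors, then $a_l\la N^2a_k$. With \eqref{e:anc} we deduce
\begin{equation}\label{e:mono}
\sigma_l\la\sigma_k,\qquad r_la_l\la r_ka_k,\qquad r_lD_l\la r_kD_k .
\end{equation}
Since each packet has $O(H^{2/J})$ heavy segments, we also have
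\begin{equation}\label{e:heavy}
\|\Pi_{kl}\|\la1\quad\text{and}\quad m_l\la m_k\qquad\text{if the levels $k,\dots,l-1$ are heavy.}
\end{equation}

\begin{lemma}\label{l:light}
Let $k$ be a light level and $l>k$.

(1) $D_l\la D_k(r_k/r_l)^{1/2}$.

(2) $D_l\la D_k(\sigma_k/\sigma_l)^{1/2}+a_l(r_k/r_l)^{1/2}$.

(3) If $2l-k<J$, then $a_{2l-k}\la(D_k^2/a_k)\,\sigma_k/\sigma_l$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:light}]
Write $\nu=\nu(\bS_k)$. Let $\theta\le1$ be a scale with $w=r_l\theta\ge w_k$, and let $N$ be the common size of $N_k(T';Hw,H\theta)$ on $\bS_l$. At every height in $I_{T'}$, these $N$ packets and the ancestors of $T'$ lie in one bush of size $(H^2w,H^2\theta)$. By \eqref{e:prop} and Lemma \ref{l:inc}(2), $\sigma_l\la(\nu w/(w_kN))^2\sigma_k$. That is,
\begin{equation}\label{e:N}
N\la\nu(w/w_k)(\sigma_k/\sigma_l)^{1/2}.
\end{equation}

For (3) take $\theta=\theta_{2l-k}$, so that $w=w_k$. A packet of $\bS_{2l-k}$ has an ancestor $T'\in\bS_l$, and its ancestors of level $k$ lie in $B(z_{T'},\xi_{T'};Hw,H\theta)$. Hence $a_{2l-k}\la N^2a_k$, and \eqref{e:N} gives (3).

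For (1) and (2), take a box $B$ of angle $\theta$ that attains $\nu(\bS_l)$, and put $w=r_l\theta$. If $w\ge w_k$, then $D_l\ll N\mu_k/w$ by \eqref{e:prop}. Now (1) follows from Lemma \ref{l:inc}(1), and (2) from \eqref{e:N}.

Suppose $w<w_k$. Then $\nu(\bS_l)\ll\theta/\theta_l<(r_k/r_l)^{1/2}$, which gives (2). We have $w=w_j$ for some $k<j\le l$. The packets of $B$ have $\la1$ ancestors $T'\in\bS_j$ in each direction. Let $N_{T'}$ be the number of light ancestors of $T'$ in $\bS_k$. Lemma \ref{l:inc}(1), for bushes of width $Hw_k$, gives
\[
\max N_{T'}\la(\nu\theta_j/\theta_k)^{1/2},\qquad\sum N_{T'}\la(\nu\theta/\theta_k)^{1/2}.
\]
By \eqref{e:prop} and $\theta_j=1/(tr_l\theta)$,
\[
D_lr_l\theta\la\mu_k\frac{\theta_k}{\theta_j}\sum N_{T'}^2\la\nu\mu_k(\theta/\theta_j)^{1/2}=D_k\theta(r_kr_l)^{1/2}.
\]
This is (1).
\end{proof}

Let $k^*$ be the first light level of the chain, or $J-1$ if there is none. The quantity $\sigma_kD_k^2$ plays the role of a sixth moment. We show that it does not grow after $k^*$.

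\begin{proposition}\label{p:six}
Let $\epsilon>0$. If $J\ge J_0(\epsilon)$ and $t\ge t_0(J)$, every chain satisfies
\[
\sigma_{J-1}D_{J-1}^2\le t^\epsilon\sigma_{k^*}D_{k^*}^2 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:six}]
Otherwise there is a sequence of counterexamples with $J\to\infty$, and with $t$ so large that all losses in $\la$ are $t^{o(1)}$. For $v\in[-1,2]$, let $k$ be the integer in $[k^*,J-1]$ nearest to $Jv$, and put
\[
\mathsf D(v)=\log_tD_k,\qquad\mathsf a(v)=\log_ta_k,\qquad\mathsf x(v)=-\log_t\sigma_k .
\]
These functions are uniformly bounded. By \eqref{e:mono}, $\mathsf D(v)-v$, $\mathsf a(v)-v$ and $-\mathsf x(v)$ are nonincreasing up to $o(1)$. By Helly's theorem we may assume that they converge pointwise, and we keep the same names for the limits. By monotonicity, the values along any sequence tending to a point of continuity converge as well. We may also assume that the sets $\{k/J:k\text{ light}\}$ converge to a compact set $\mathcal T$.

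Put $\mathsf Z=2\mathsf D-\mathsf x$ and $\mathsf Z^*(v)=\sup_{v'\le v}\mathsf Z(v')$. Then $\mathsf Z^*$ is Lipschitz, and it is constant on each side of $[\min\mathcal T,1]$. Also $\mathsf Z^*(2)\ge\mathsf Z^*(-1)+\epsilon$. So there is a point $v\in(\min\mathcal T,1)$ at which $\mathsf D,\mathsf a,\mathsf x,\mathsf Z^*$ are differentiable and $(\mathsf Z^*)'(v)>0$. At this point the nonnegative function $\mathsf Z^*-\mathsf Z$ vanishes, and therefore $\mathsf Z'(v)>0$.

Suppose $v\notin\mathcal T$, and let $v_0$ be the largest element of $\mathcal T$ below $v$. Let $l$ be the level nearest to $Jv$, and $k$ the last light level before it. Lemma \ref{l:light}(1) and \eqref{e:heavy} give $\sigma_lD_l^2\la\sigma_kD_k^2$. Since $k/J\to v_0$, we get $\mathsf Z(v)\le\mathsf Z^*(v_0)<\mathsf Z^*(v)$, a contradiction.

Suppose $v\in\mathcal T$. For small $h>0$ outside a countable set, Lemma \ref{l:light}(2) and (3) give
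\begin{align*}
\mathsf D(v+h)&\le\max\bigl\{\mathsf D(v)+\tfrac12(\mathsf x(v+h)-\mathsf x(v)),\ \mathsf a(v+h)+\tfrac h2\bigr\},\\
\mathsf a(v+2h)&\le2\mathsf D(v)-\mathsf a(v)+\mathsf x(v+h)-\mathsf x(v).
\end{align*}
If $\mathsf a(v)<\mathsf D(v)$, the first line gives $2\mathsf D'(v)\le\mathsf x'(v)$. If $\mathsf a(v)=\mathsf D(v)$, then $\mathsf a'(v)=\mathsf D'(v)$ because $\mathsf a\le\mathsf D$, and the second line gives the same inequality. In both cases $\mathsf Z'(v)\le0$, again a contradiction.
\end{proof}

By Proposition \ref{p:six} and \eqref{e:mono}, the quantity \eqref{e:leaf} is
\[
\la t^\epsilon\sigma_{k^*}D_{k^*}^{7/5}=t^\epsilon m_{k^*}\bigl(D_{k^*}r_{k^*}^{5/7}\bigr)^{7/5}.
\]
Take a box of size $(w,\theta)$ that attains $\nu(\bS_{k^*})$. Its ancestors at the level $l$ with $w_l=\min(w,w_0)$ lie in $\la1$ admissible bushes of the same size. Hence $D_{k^*}r_{k^*}^{5/7}\la u_l$ by \eqref{e:prop}. Choose $j\le k^*$ with $u=u_j$ maximal, and put $m=m_j$. By \eqref{e:heavy}, $m_{k^*}\la m$. So \eqref{e:goal} will follow from
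\begin{equation}\label{e:goal2}
m\la Yu^{-7/5}.
\end{equation}

\medskip\noindent\emph{Test functions.}
Let $Q$ run over the $K$ sets in property (c) at level $j$, and let $(w,\theta)$ be their size. Put
\[
\beta=u\theta^{5/7}w^{2/7},\qquad\kappa=\beta/\theta,\qquad s=\max(w,t^{-1/2})/\theta,\qquad\Xi=us^{-3/7}.
\]
Then $m\asymp K\beta$, $w/\theta=r_j^{1/2}s$ and $t^{-1/2}\le s\le r_j^{1/2}$. It follows that
\begin{equation}\label{e:par}
ut^{-2/7}\le\kappa\le us^{2/7},\qquad\kappa^3\Xi^4\ge u^7,\qquad\beta\kappa/\Xi=ur_j^{2/7}s\theta .
\end{equation}
From now on we replace $\theta$ and $s$ by $\min(1,H\theta)$ and $\min(1,Hs)$, keeping $\beta,\kappa,\Xi$ unchanged. The identities above then hold up to factors $\la1$.

Let $g_Q\in\Omega_Y$ be the image under $g$ of the unit vector given by the centre $(z,\xi)$ of the bush containing $Q$. Define
\[
f_Q=\Pi_{0j}^*(c^{(j)}1_Q),\qquad\Psi_Q=\sum_{T\in\bS_0}f_Q(T)\Psi_T .
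\]

\begin{lemma}\label{l:sys}
The family $(\Psi_Q,g_Q)$ has the following properties.

(1) $\Psi_Q$ is a combination, with coefficients $O(t^{O(1)})$, of beams supported at bounded distance from $iY$. Each axis has a tangent vector $g_Qb$ with $b\in\cR(\theta,s)$.

(2) $\langle\phi,\Psi_Q\rangle\ge\beta$, and $\|\sum_{Q\in\mathcal S}\Psi_Q\|_2^2\la\beta\#\mathcal S$ for every subfamily $\mathcal S$.

(3) Let $h\in G$, $b=g_Q^{-1}hg_{Q'}$ and $d=\min(1,s+|b^-|)$. Then $\langle\Psi_Q\circ h,\Psi_{Q'}\rangle$ is negligible unless $b\in\cR(\theta,d)$, and it is always $\la\beta\min(1,\kappa/(\Xi d))$.

(4) For $g'\in G$ and $s\le d\le1/Y$, the number of $Q$ with $g_Q\in g'\cR(\theta,d)$ is $\la ud^{2/7}/\kappa$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:sys}]
By \eqref{e:anc}, (1) holds with $b$ within $O(s\theta)$ of a rotation through an angle $O(\theta)$. We have $\langle\phi,\Psi_Q\rangle=\|c^{(j)}1_Q\|_2^2$, and the rest of (2) follows from \eqref{e:heavy}.

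(3) By \eqref{e:beam} and integration by parts, $\langle\Psi_T\circ h,\Psi_{T'}\rangle$ is $O(1)$. It is negligible unless the axis of $T$ and the $h$-image of the axis of $T'$ have unit tangent vectors, at bounded distance from $iY$, within $O(Ht^{-1/2})$ of each other. So each $T$ interacts with $\la1$ packets $T'$, and conversely. An interaction forces $b=b_1b_0b_2+O(s\theta)$, where $b_1,b_2$ are rotations through angles $O(\theta)$ and $b_0$ is bounded and diagonal. Hence $b\in\cR(\theta,d)$.

The axis of $T$ passes within $O(s\theta)$ of the points $g_Qi$ and $hg_{Q'}i$, whose distance is $\asymp|b^-|$. So $\xi_T$ is confined to an interval of length $O(s\theta/d)$, and so is $\xi_{T'}$. We know $\|f_Q\|_2^2\la\beta$. By Cauchy's inequality and \eqref{e:par}, it remains to show that $\sum|f_Q(T)|^2\la ur_j^{2/7}s\theta/d$ over such an interval.

For $j=0$ this follows from (c), since the packets lie in a bush of size $(O(s\theta),O(s\theta/d))$. For $j>0$, (c) gives $\mu_j\ll u\theta_jr_j^{2/7}$. Each $T$ is an ancestor of $O(1)$ members of $Q$, so $|f_Q(T)|^2\la u\theta_0r_j^{2/7}$ by \eqref{e:prop}. The support of $f_Q$ has $\la1$ packets in each direction, and the claim follows.

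(4) The ancestors of level $0$ of all these $Q$ lie in a bush of size $(O(\theta d),O(\theta))$. By (c), the mass of $c^{(0)}$ on it is $\la u_0\theta d^{2/7}\le u\theta d^{2/7}$. Now apply \eqref{e:heavy}.
\end{proof}

We next use the Fourier expansion. Let $\gamma\in\Gamma$, and let $v$ be the image of $(1,0)$ under $(\gamma g_Q)^{-1}$. It is a primitive vector of $g_Q^{-1}\Z^2$. The point $\gamma g_Qi$ has imaginary part $|v|^{-2}$. The covector dual to $\gamma g_Q$ has $dx$-component $-\I v^2$, and this component is constant along geodesics.

Suppose $|\R v^2|\le\eta|v|^2$ with $\eta\ge\max(\theta,s)$. By Lemma \ref{l:sys}(1), \eqref{e:mom} and \eqref{e:beam}, the Fourier transform of $\Psi_Q\circ\gamma^{-1}$ in $x$ is negligible except at the frequencies
\[
2\pi n/t=-\I v^2+O(\theta\eta|v|^2).
\]
Let $\mathcal D'$ be a disc of bounded radius about $iY$ that contains all the supports. If $\mathcal N$ contains these frequencies for every $Q\in\mathcal S$, then Lemma \ref{l:sys}(2) and Cauchy's inequality give
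\begin{equation}\label{e:loc}
\beta\#\mathcal S\la\int_{\gamma\mathcal D'}|\phi_{\mathcal N}|^2\frac{dxdy}{y^2}.
\end{equation}

Take $\gamma=1$, $\eta=1$ and all $Q$, so that $\#\mathcal N\ll K(1+t\theta/Y)$. Lemma \ref{l:four}(2) gives $m\la\min(1,K(\theta+Y/t))^{3/4}$. Since $K\theta\la m/\kappa$ and $\theta\ge t^{-1/2}$,
\begin{equation}\label{e:mk}
m\la1,\qquad m\kappa^3\la(1+Yt^{-1/2})^3 .
\end{equation}
If $t^{1/2}\le Y\le t^{2/3}$, then \eqref{e:par} gives
\[
mu^{7/5}\la(m\kappa^3)^{7/15}t^{2/5}\la Y^{7/5}t^{-3/10}\le Y,
\]
which is \eqref{e:goal2}. So assume $Y\le t^{1/2}$.

Let $C_2$ be a large absolute constant, and $C_1$ a much larger one. We may assume $mu^{7/5}\ge H^{C_1}Y$. Then \eqref{e:mk} gives $\kappa^3\le u^{7/5}$ and $Y\kappa\le u^{7/5}$. With \eqref{e:par} we obtain
\begin{equation}\label{e:Xi}
\Xi\ge u^{7/5}\ge H^{C_1/2}Y,\qquad\Xi\ge Y\kappa .
\end{equation}
Put $M=H^{-C_2}\Xi/\theta$. Then $M\theta\ge Y$ and $H\le M\le t^2$.

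\begin{lemma}\label{l:amp}
Any family of $K$ pairs $(\Psi_Q,g_Q)$, with $g_Q\in\Omega_Y$, that has the four properties of Lemma \ref{l:sys} satisfies
\[
K\beta\la Y(M^{-1/2}+u^{-7/5}).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:amp}]
In this proof write $m=K\beta$ and $L=M^{1/2}/2$. Let $U_n$ be the part of $T_n$ that comes from primitive matrices, so that $U_p=T_p$ and $U_{p^2}=T_p^2-1-1/p$. For $q=1$ or $q=2$ there is a set $\mathcal P$, containing at least half of the primes in $[L,2L]$, on which the eigenvalue of $U_{p^q}$ on $\phi$ has modulus at least $1/2$. Let $x_p$ be its sign, and put
\[
\mathcal M_{\mathcal P}=L^{-2}\sum_{\substack{p,p'\in\mathcal P\\p\ne p'}}x_px_{p'}U_{(pp')^q}
=\Bigl(L^{-1}\sum_{p\in\mathcal P}x_pU_{p^q}\Bigr)^2-L^{-2}\sum_{p\in\mathcal P}U_{p^q}^2 .
\]
By Lemma \ref{l:four}(1), its eigenvalues lie in $[-H/L,H]$ on all cusp forms with parameter at most $t^2$. The same holds trivially on the Eisenstein series. If $q=2$, let $\mathcal M=\mathcal M_{\mathcal P}$. If $q=1$, split $\mathcal P$ into halves and let $\mathcal M=\mathcal M_{\mathcal P'}\mathcal M_{\mathcal P''}$.

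In both cases $\mathcal M\ge-H^2/L$ on this part of the spectrum, and the eigenvalue of $\mathcal M$ on $\phi$ is $\ga1$. The operator involves a set $\mathcal H$ of matrices of height at most $M$, with weights $O(M^{q-4})$. For $h\in\mathcal H$, the number $(\hgt h)^{2/q}$ is a product of $4/q$ distinct primes of $\mathcal P$.

Let $\Phi=\sum_Q\sum_{\gamma\in\Gamma}\Psi_Q\circ\gamma$. The disc $\mathcal D'$ covers $\mathbb X$ with multiplicity $O(Y)$. So $\langle\phi,\Phi\rangle\ge m$ and $\|\Phi\|_2^2\la Ym$. By \eqref{e:beam}, the mean of $\Phi$ and its spectral components above $t^2$ are negligible. Expanding $\langle\mathcal M\Phi,\Phi\rangle$ spectrally, we obtain
\begin{equation}\label{e:HM}
m^2\la\frac{Ym}L+M^{q-4}\sum_d\beta\min\Bigl(1,\frac\kappa{\Xi d}\Bigr)\sum_{Q,Q'}n_d(Q,Q').
\end{equation}
Here $d\in[s,1]$ is dyadic, and $n_d(Q,Q')$ counts the $h\in\mathcal H$ with $g_Q^{-1}hg_{Q'}\in\cR(\theta,d)$. Let $d_0$ be a small constant times $1/(\theta M^2)$, so that $d_0\le1/Y$.

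Suppose first that $d\ge d_0$. We claim that
\begin{equation}\label{e:far}
M^{q-4}\sum_{Q,Q'}n_d(Q,Q')\la K^2\theta d\,(M\theta+Y/m).
\end{equation}
For $q=1$ this follows from Lemma \ref{l:count}(1) and $Y\le M\theta$. For $q=2$ we check the hypothesis of Lemma \ref{l:avg}. Sum \eqref{e:loc} over $\gamma$ modulo translations, with $\mathcal N$ an interval of length $O(1+t\theta\eta X^2)$. Note that $1/(tX^2)\ll Y/t\le\theta\eta$. By Lemma \ref{l:four}(2), the number of pairs $(Q,v)$ is
\[
\la\beta^{-1}YX^2(\theta\eta)^{3/4}\le(Y/m)K\eta X^2 .
\]
So we may take $W\la Y+Y/m$, and \eqref{e:far} follows. These $d$ contribute
\begin{equation}\label{e:far2}
\la m^2M\theta/\Xi+Ym/\Xi
\end{equation}
to \eqref{e:HM}. The power of $H$ lost so far does not depend on $C_1$ or $C_2$.

Now suppose that $d<d_0$. Fix $Q$ and write $n(Q')=n_d(Q,Q')$. If $h_1,h_2$ are counted by the same $n(Q')$, then $h_0=h_1h_2^{-1}$ is counted by $N_q(g_Q,g_Q;M^2)$, with a larger $C_0$.

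When $q=2$, call the pair $(h_1,h_2)$ degenerate if a prime $p$ divides $\hgt h_1$ but not $\hgt h_0$. Then $\hgt h_1=pp_1$, $\hgt h_2=pp_2$, and $\hgt h_0$ divides $p_1p_2$. Given $h_1$, this leaves $O(L)$ values of $\hgt h_0$, all at most $M$. By Lemma \ref{l:count}(3), each $h_1$ lies in $\la L$ degenerate pairs. When $q=1$ we call no pair degenerate.

We count the other pairs with a given $h_0$, up to $(h_1,h_2)\mapsto(h_1\gamma,h_2\gamma)$. In the Hecke tree at $p$, with base vertex $o$, the vertex $h_1o$ is at distance $0$ or $q$ from each of $o$ and $h_0o$. This determines it up to $O(1)$ choices, with two exceptions.
\begin{itemize}
\item If $q=1$, a prime common to $h_1$ and $h_2$ may be absent from $h_0$. There are then $O(L^2)$ choices of the prime and the vertex.
\item If $q=2$, a common prime may have $h_0o$ at distance $2$ from $o$. There are then $O(L)$ choices of the vertex.
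\end{itemize}
Each exception lowers $\hgt h_0$ by a factor $\asymp L$. So there are $O((M^2/\hgt h_0)^{3-q})$ classes of pairs for each $h_0$. By Lemma \ref{l:count}(2) and $d<d_0$, there are $\la M^{6-2q}Y/\theta$ classes in all.

For a given class there are $O(Y)$ possible $\gamma$, and then $\la ud^{2/7}/\kappa$ possible $Q'$ by Lemma \ref{l:sys}(4). Therefore
\[
\sum_{Q'}n(Q')^2\la L\sum_{Q'}n(Q')+Y^2M^{6-2q}ud^{2/7}/\beta .
\]
By Cauchy's inequality, $\sum_{Q'}n(Q')\la KL+YM^{3-q}(Kud^{2/7}/\beta)^{1/2}$. Also $d^{1/7}\min(1,\kappa/(\Xi d))\le(\kappa/\Xi)^{1/7}$. So these $d$ contribute
\begin{equation}\label{e:near}
\la\frac{m^2}{\beta M^{3/2}}+m^{3/2}\,\frac{Yu^{1/2}(\kappa/\Xi)^{1/7}}{\beta M}
\la H^{2C_2}\bigl(m^2u^{-7/3}+m^{3/2}Yu^{-3/2}\bigr)
\end{equation}
to \eqref{e:HM}. In the last step we used $\beta M\ga H^{-C_2}\kappa\Xi$ and $\kappa^3\Xi^4\ge u^7$.

By the choice of $C_2$ and $C_1$, and by \eqref{e:Xi}, the terms with $m^2$ in \eqref{e:far2} and \eqref{e:near} are absorbed by the left side of \eqref{e:HM}. We are left with
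\[
m\la YM^{-1/2}+Y\Xi^{-1}+Y^2u^{-3}.
\]
The lemma now follows from \eqref{e:Xi}.
\end{proof}

To obtain \eqref{e:goal2}, it remains to show that $M\ga u^{14/5}$. Fix one $Q$, and consider the translates of $(\Psi_Q,g_Q)$ by the integers $0\le n<Y$. They inherit (1), (3) and the first part of (2) in Lemma \ref{l:sys}. Two distinct translates have $|b^-|\asymp|n-n'|/Y$. So their inner product is
\[
\la\frac{\beta\kappa Y}{\Xi|n-n'|}\le\frac\beta{|n-n'|}
\]
by \eqref{e:Xi}, and this gives the second part of (2). In (4) only $O(1)$ translates are counted, while $ud^{2/7}\ge\kappa$ by \eqref{e:par}.

Lemma \ref{l:amp} therefore applies to the translates and gives $\beta\la M^{-1/2}+u^{-7/5}$. If $M\le u^{14/5}$, this yields $\kappa\Xi\la\beta M\la M^{1/2}$. Then
\[
u^7\le(\kappa\Xi)^3\,\Xi\la M^{5/2}.
\]
So $M\ga u^{14/5}$ in every case, and Lemma \ref{l:amp} for the original family gives \eqref{e:goal2}. This proves \eqref{e:goal}, and with it Theorem \ref{t:main}.

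\section{Proof of Theorem \ref{t:cpt}}

We follow Section 3 with $Y=1$, with $\mathcal O$ in place of $M_2(\Z)$, and with primes that do not divide the discriminant. The argument up to and including Lemma \ref{l:sys} uses only the eigenvalue equation on a disc. So it again suffices to prove \eqref{e:goal2}.

Lemma \ref{l:sys}(2) gives $m\la1$. We may assume $mu^{7/5}\ge H^{C_1}$. Then $\Xi\ge u\ge H^{C_1/2}$, and $M=H^{-C_2}\Xi/\theta$ satisfies $M\theta\ge1$ and $H\le M\le t^2$.

Lemma \ref{l:count} holds with the same proof, since the lattices $g^{-1}\mathcal Og'$ have bounded shape and $\mathcal O$ has no nonzero nilpotent element. In the proof of Lemma \ref{l:avg}, the equation $\det(h_1-h_2)=0$ now forces $h_1=h_2$. Thus $N_2(g,g';M)\ll M\theta+M^3\theta^2d$ for all $g,g'\in\Omega_1$. The bound for the eigenvalues of $\mathcal M_{\mathcal P}$ follows from the Jacquet--Langlands correspondence, because Lemma \ref{l:four}(1) holds for newforms of fixed level.

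Consequently the proof of Lemma \ref{l:amp} applies without the terms $Y/m$ and $Y/\Xi$, which were the only ones that needed the Fourier expansion. It gives $m\la M^{-1/2}+u^{-3}$. Since $\beta\ll m$, the last paragraph of Section 3 gives $M\ga u^{14/5}$. Hence $m\la u^{-7/5}$, and Theorem \ref{t:cpt} is proved.

\begin{thebibliography}{Sound}
\bibitem[Bo]{Bo} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. 1 (1991).
\bibitem[BuK]{BuK} J. Buttcane and R. Khan, \emph{On the fourth moment of Hecke--Maass forms and the random wave conjecture}, Compos. Math. 153 (2017).
\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
\bibitem[GWX]{GWX} C. Gao, S. Wu and Y. Xi, \emph{Sharp microlocal Kakeya--Nikodym estimates for eigenfunctions with applications}, preprint (2025).
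\bibitem[HH]{HH} J. Hou and X. Huang, \emph{$L^q$-norm bounds for arithmetic eigenfunctions via microlocal Kakeya--Nikodym estimate}, arXiv:2602.05697.
\bibitem[HoL]{HoL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem[HuK]{HuK} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.
\bibitem[IwS]{IwS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem[Ki]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.
\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[KS]{KS} D. Kleinbock and N. de Saxc\'e, \emph{Rational approximation on quadrics: a simplex lemma and its consequences}, Enseign. Math. 64 (2018).
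\bibitem[Li]{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem[Lin]{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem[LY]{LY} Xiaoqing Li and M. Young, \emph{Additive twists of Fourier coefficients of symmetric-square lifts}, arXiv:1106.1456.
\bibitem[Ma]{Ma} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016).
\bibitem[Mo]{Mo} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.
\bibitem[OA]{OA} OpenAI, \emph{Elliptic capacity propagation and Fourier restriction to the sphere}, preprint (2026), github.com/openai/math.
\bibitem[OS]{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.
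\bibitem[RW]{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.
\bibitem[Sa]{Sa} P. Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. 40 (2003).
\bibitem[So]{So} C. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988).
\bibitem[Sound]{Sound} K. Soundararajan, \emph{Quantum unique ergodicity for $SL_2(\Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).
\bibitem[Te]{Te} N. Templier, \emph{Hybrid sup-norm bounds for Hecke--Maass cusp forms}, J. Eur. Math. Soc. 17 (2015).
\bibitem[Wo]{Wo} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana 11 (1995).
\bibitem[WW]{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.
\bibitem[Zh]{Zh} T. Zhu, \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.
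\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
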